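# A Lefschetz theorem for the Uhlenbeck compactifications of $SO(3)$-instanton moduli spaces

Claude

*Autonomous unpublished manuscript*

## 1. Introduction

The $S$-duality conjecture of Vafa and Witten [V-W] is a statement about the topology of instanton moduli spaces. For algebraic surfaces, Li and Qin [L-Q] found how the virtual Hodge polynomials of the Gieseker and Uhlenbeck compactifications change under a blowup. Their formulae do not say what the cohomology is on the surface one starts from.

Much is known on rational, ruled and $K$-trivial surfaces (see [Yos, Bea, Mar]). In general the Atiyah–Jones conjecture and the conjecture of Coskun and Woolf [C-W] predict that the cohomology stabilizes as $c_2$ grows. Taubes [Tau] identified the limit for instantons, and stabilization was proved for $S^4$ and for ruled surfaces in [BHMM, H-M]. On an arbitrary surface, J. Li [Li2] computed the first two Betti numbers.

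In this paper we compute the pure part of the cohomology of the Uhlenbeck compactification in a range of degrees which is asymptotic to the middle degree. We treat all $SO(3)$-bundles whose class $w_2$ is not algebraic. The surface may be of general type, and the moduli spaces may be singular.

We need some notation. Let $X$ be a simply connected smooth complex projective surface. Fix a class $w\in H^2(X,\mathbb Z/2)$ which is not the reduction of a divisor class. When $p_g(X)>0$, at least three quarters of all classes have this property, and they all enter the $SO(3)$ partition function [V-W, J-K]. A *twisted sheaf* is a coherent sheaf of weight one on the $\mu_2$-gerbe with class $w$. The image of $w$ in the Brauer group of $\mathbb C(X)$ is nonzero, so no twisted sheaf has rank one.

Let $G_n$ be the Gieseker moduli space of rank-2 torsion-free twisted sheaves with trivial determinant and $c_2=n$. All these sheaves are stable, and $G_n$ is projective. It is nonempty exactly for $n\in n_0+\mathbb Z_{\ge0}$, where $n_0\ge 0$ is rational, and it has dimension $4n-3\chi(\mathcal O_X)$ for large $n$ [deJ, H-S, Lie]. Its locally free points are the $SO(3)$-instantons with $w_2=w$ and $p_1=-4n$.

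The Uhlenbeck compactification $U_n$ consists of the pairs $(V,z)$, where $V$ is locally free, $z$ is an effective 0-cycle, and $c_2(V)+\deg z=n$. It has the quotient topology for the map
$$G_n\to U_n,\qquad E\mapsto (E^{\vee\vee},z(E)),$$
where $z(E)$ is the cycle of $E^{\vee\vee}/E$. Adding a fixed point $x_0$ to $z$ embeds $U_n$ in $U_{n+1}$.

All cohomology has rational coefficients. The *pure part* $\operatorname{Gr}^W_kH^k(U_n)$ is the image of $H^k(U_n)$ in the cohomology of any resolution of $G_n$ [Del]. If $\mathbb E$ is the universal sheaf and $\gamma\in H^2(X)\oplus H^4(X)$, Donaldson's class $\mu(\gamma)=\int_X\gamma\, c_2(\mathbb E)$ descends to the pure part (Lemma 4.5).

There is a constant $c$, depending only on $X$ and $w$, for which the following two theorems hold for all $n\ge1$.

**Theorem 1.1.** *The restriction $\operatorname{Gr}^W_jH^k(U_{n+1})\to \operatorname{Gr}^W_jH^k(U_n)$ is an isomorphism whenever $4k-3j\le 4n-cn^{2/3}$.*

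**Theorem 1.2.** *The ring homomorphism*
$$\mu:\operatorname{Sym}\big(H^2(X)\oplus H^4(X)\big)\longrightarrow\bigoplus_k\operatorname{Gr}^W_kH^k(U_n)$$
*is an isomorphism of Hodge structures in every degree $k\le 4n-cn^{2/3}$. In these degrees the Hodge numbers of the pure part are the coefficients of*
$$\frac1{(1-x^2)^{p_g}\,(1-xy)^{h^{1,1}(X)}\,(1-y^2)^{p_g}\,(1-x^2y^2)}.$$

The leading term $4n$ is optimal. Indeed, if $\sigma\neq0$ is a holomorphic 2-form, then $\mu(\sigma)^i$ has type $(2i,0)$ and vanishes once $2i>\dim U_n$.

Section two introduces an invariant $\nu$ which combines degrees and weights. Section three bounds $\nu$ for sheaves which are locally free along an ample curve, and section four transfers the bound to the Uhlenbeck spaces. Theorem 1.1 is proved in section five, and Theorem 1.2 in section six. The use of restriction to a curve, of elementary modifications and of the Lefschetz theorem goes back to O'Grady [O'G] and J. Li [Li2]. Other borrowed ideas are credited where they appear.

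## 2. The invariant $\nu$

In this section we collect the formal properties of $\nu$, and we check that $U_n$ is a projective variety.

We use the six operations on mixed sheaves. Only weights enter the estimates, so one may use either mixed Hodge modules [Sai] or mixed $\ell$-adic sheaves on a model of finite type [BBD, §6]. The universal sheaf lives on a $\mu_2$-gerbe over $G_n$ with the same rational cohomology, and we do not distinguish the two.

For a complex $K$ with weights, put
$$\nu(K)=\min\{4k-3j \mid \operatorname{Gr}^W_jH^k(K)\ne0\}.$$
For a variety $Y$, put $\nu(Y)=\nu(H_c^*(Y))$. The following properties hold.

**(2.1)** $\nu$ is additive under tensor products. The shift $[-1]$ adds $4$, and $(-a)[-2a]$ adds $2a$. For a filtered complex, $\nu$ is at least its minimum on the graded pieces. If $H^k_c(Y)=0$ for $k<v$, then $\nu(Y)\ge v$, because $H^k_c(Y)$ has weights at most $k$.

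**(2.2)** For a mixed complex $K$ on a variety $T$, we have $\nu(H_c^*(T,K))\ge\min_t\nu(K_t)$. Indeed, if a sheaf has stalks of weight at most $j$, then its $H^i_c$ has weights at most $j+i$. In particular $\nu(Y)\ge\min_t\nu(Y_t)$ for every morphism $Y\to T$.

**(2.3)** Suppose that $Y$ carries a family of bundles on a projective scheme. Then $\nu(Y)$ is at least the minimum of $\nu$ over the loci of constant isomorphism type. Indeed, apply Rosenlicht's theorem to a Quot scheme. It partitions $Y$ into finitely many locally closed sets, on each of which these loci are the fibres of a morphism.

**(2.4)** Let $Y'\to Y$ be a torsor under a connected linear group of rank $r$, whose maximal unipotent subgroups have dimension $u$. Then
$$\nu(Y)+2u\le\nu(Y')\le\nu(Y)+2u+4r.$$
Indeed, if $B$ is a Borel subgroup, then $\nu(Y'/B)=\nu(Y)$ by the Leray–Hirsch theorem. A $\mathbb G_a$-torsor adds $2$. By the Gysin sequence a $\mathbb G_m$-torsor adds at least $2$. It adds at most $4$, since a class of minimal $\nu$ is not divisible by the Euler class and so survives in the next degree.

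**Lemma 2.5.** *$U_n$ is a projective variety. The maps $G_n\to U_n$ and the addition maps $U_n\times X\to U_{n+1}$ are morphisms.*

*Proof.* Fix $V_0\in G_{n_0}$. It is locally free because $n_0$ is minimal. For $E\in G_n$, the double dual of the ordinary sheaf $F=\mathcal Hom(V_0,E)$ is polystable. To see this, pull back to a finite cover which splits the gerbe and apply [H-L, §3.2].

We therefore get a morphism from $G_n$ to the projective moduli space of slope-semistable sheaves of rank 4. Its fibres are given by fixing $F^{\vee\vee}$ and $z(F)=2z(E)$ (see [Li1] and [H-L, §8.2]). Now $E^{\vee\vee}$ is a summand of $V_0\otimes F^{\vee\vee}$, so $F^{\vee\vee}$ leaves finitely many choices for it. Punctual Quot schemes are connected. Hence the Stein factorization of this morphism is $U_n$.

We replace $U_n$ by its weak normalization and $G_n$ likewise. Addition is induced by passing to a subsheaf of colength one. So it is continuous with algebraic graph, and is a morphism. ∎

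## 3. The Gieseker spaces $G_n^C$

In this section we estimate $\nu$ for sheaves which are locally free along a curve. If the restriction to the curve is not too unstable, we use Artin's vanishing theorem. Otherwise we lower $c_2$ by an elementary modification.

Fix a very ample divisor $H$ and a smooth curve $C\in|2H|$ through $x_0$. We require $(C-2K_X)\cdot H>0$ and $H^i(\mathcal O_X(C))=0$ for $i>0$. Let $g$ be the genus of $C$, and put $X^\circ=X-C$.

Let $G^C_n\subset G_n$ be the open set of sheaves which are locally free along $C$. For a rank-2 twisted bundle $\mathcal E$ on $C$ with trivial determinant, let $G_n(\mathcal E)\subset G_n^C$ be the locus where $E|_C\cong\mathcal E$. Let $d(\mathcal E)$ be twice the maximal degree of a line subbundle of $\mathcal E$.

For a twisted bundle $\mathcal E_h$ on the thickened curve $hC$, let $F(\mathcal E_h)$ be the space of sheaves $E\in G_n$ with a framing $E|_{hC}\cong\mathcal E_h$. By a *class* in $F(\mathcal E_h)$ we mean a subset on which the framed bundle $E^{\vee\vee}$ and the cycle $z(E)$ are fixed.

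**Lemma 3.1.** *Let $f$ be a proper morphism from $F=F(\mathcal E_h)$ to an affine variety, whose fibres are finite unions of classes. Then $H^k_c(F)=0$ for $k<v$, where $v=4n-4\chi(\mathcal O_X(-hC))$.*

*Proof.* By Artin's theorem [BBD, §4.1], it is enough to show that $Rf_*\mathbb Q$ lies in perverse degrees $\ge v$. This can be checked near a single class $Z$, given by a framed bundle $V$ and a cycle $\sum j_xx$.

Consider complexes of twisted sheaves whose $H^0$ is torsion-free, whose $H^1$ has finite support in $X^\circ$, and which have no other cohomology. Those framed by $\mathcal E_h$ form an algebraic stack $\mathfrak F$ by [T-V]. Its point
$$P=V\oplus\bigoplus_x\mathbb C_x^{\,j_x}[-1]$$
has stabilizer $\Gamma=\prod GL(j_x)$. The tangent and obstruction spaces $\operatorname{Ext}^i(P,P(-hC))$, for $i=1,2$, are
$$T=T_0\oplus\bigoplus_x\Big(\mathfrak{gl}(j_x)^{\oplus2}\oplus\operatorname{Hom}(\mathbb C^2,\mathbb C^{j_x})\oplus\operatorname{Hom}(\mathbb C^{j_x},\mathbb C^2)\Big),\qquad O=O_0\oplus\bigoplus_x\mathfrak{gl}(j_x).$$
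Here $\Gamma$ acts trivially on $T_0$ and $O_0$. By Riemann–Roch, $\dim T-\dim O-\dim\Gamma=v$.

Since $\Gamma$ is reductive, [AHR, Theorem 1.1] gives an affine $\Gamma$-scheme $S$ and an étale map $[S/\Gamma]\to\mathfrak F$ which sends a fixed point to $P$. On a saturated analytic neighbourhood of that point, $S$ is the zero set of an equivariant Kuranishi map $T\to O$ whose leading term is the Yoneda square. Write this map as $(s_0,s)$, where $s_0$ is the $O_0$-component. The leading term of $s$ is then the ADHM map $[B_1,B_2]+IJ$ at each $x$.

Next we locate $Z$ in this chart. A point of the nullcone of $S$ gives a filtered complex with graded object $P$. Conversely, such a filtration is a map $[\mathbb A^1/\mathbb G_m]\to\mathfrak F$. Together with a second filtration of the same complex it gives a map $[\mathbb A^2/\mathbb G_m^2]\to\mathfrak F$. Both maps send the origin to $P$, so they lift uniquely to $[S/\Gamma]$ by coherent completeness [AHR, Theorem 1.3].

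Hence the orbits in the nullcone correspond bijectively to the iterated extensions of the summands of $P$, and their filtrations come from one-parameter subgroups. Such an extension is a sheaf exactly when it has no quotient $\mathbb C_x[-1]$. By the Hilbert–Mumford criterion this is ADHM stability.

It follows that near $Z$, the space $F$ is cut out of $Y=\{s=0\}^{\rm st}/\Gamma$ by the $\dim O_0$ components of $s_0$. These are functions on $T/\!/\Gamma$.

We claim that $Y$ is smooth of dimension $v+\dim O_0$, and semismall over $T/\!/\Gamma$, near the origin. Replace $s(\xi)$ by $t^{-2}s(t\xi)$. This gives a family $Y_t$ which is proper over a neighbourhood of the origin in $\mathbb A^1\times T/\!/\Gamma$. The fibre $Y_0$ is the product of $T_0$ and of moduli spaces of framed sheaves on $\mathbb P^2$. It is cut out transversally and is semismall [Nak, Bar].

Transversality is an open condition. So is the inequality $\dim(Y_t\times_{T/\!/\Gamma}Y_t)\le\dim Y_t$. By properness, both hold over a neighbourhood of the origin for small $t$. Rescaling proves the claim.

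The direct image of $\mathbb Q_Y$ is therefore concentrated in perverse degree $v+\dim O_0$. Restricting to the zero set of one function lowers the bound by at most one. So the direct image of $\mathbb Q_F$ on $T/\!/\Gamma$ lies in perverse degrees $\ge v$. Near $Z$, this map and $f$ have the same Stein factorization, and finite direct image preserves and detects perverse degrees. ∎

**Lemma 3.2.** *There is a constant $c_1$ such that $\nu(G_n(\mathcal E))\ge4n-c_1d^2$ whenever $d\ge\max(1,d(\mathcal E))$.*

*Proof.* We construct a map $f$ as in Lemma 3.1, for some $h=O(d)$ and for every extension $\mathcal E_h$ of $\mathcal E$.

Choose a finite map $\rho:X\to\mathbb P^2$ such that $C$ is the pullback of a line $\ell=\{t=0\}$. The functor $E\mapsto E^\flat=\rho_*\mathcal Hom(V_0,E)$ identifies twisted sheaves with modules over $\mathcal A=\rho_*\mathcal End(V_0)$. We have
$$\mathcal E^\flat=\bigoplus_{i=1}^R\mathcal O_\ell(a_i),\qquad |a_i|=O(d).$$

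Put $a=\min a_i$. Make an elementary modification along a summand with $a_i>a$. On $\ell$, the new bundle is an extension of the other summands by $\mathcal O_\ell(a_i-1)$. So its splitting type is still $\ge a$, and its degree has dropped by one. After $\sum(a_i-a)$ such steps the type is $\mathcal O_\ell(a)^R$.

Take $h=O(d)$ larger than this number of steps, and so large that
$$H^0\big(\ell,\mathcal Hom(\mathcal A\otimes\mathcal E^\flat,\mathcal E^\flat)(-i)\big)=0\quad\text{for } i\ge h.\tag{3.3}$$
The modifications give a subsheaf $\mathcal N\subset\mathcal E_h^\flat$ containing $t^{h-1}\mathcal E^\flat_h$, and an isomorphism $\mathcal N/t\mathcal N\cong\mathcal O_\ell(a)^R$.

Let $F^\flat$ be the space of torsion-free sheaves on $\mathbb P^2$, with the Chern classes of $E^\flat$, which are framed by $\mathcal E_h^\flat$ on $h\ell$. Let $N$ be the preimage of $\mathcal N$ in such a sheaf. Then $N(-a)$ is a point of the usual moduli space $M$ of sheaves trivialized on $\ell$. This space is projective over an affine variety, with fibres given by the framed double dual and the cycle [Nak].

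To recover a point of $F^\flat$ from $N$ one needs two further data. The first is a map $\psi:N\to\mathcal N$ which induces the given isomorphism on $\ell$. The second is an isomorphism $(\ker\psi)(h)|_{h\ell}\cong\mathcal E_h^\flat$ extending $\psi$. These data depend only on $N|_{2h\ell}$, and they are parametrized by an affine scheme.

The bundles on $2h\ell$ trivialized on $\ell$ have a fine moduli space $B$ which is an affine space, because $H^0(\mathcal O_\ell(-i))=0$ for $i>0$. So $F^\flat=M\times_BB'$ with $B'$ affine. Thus $F^\flat$ is proper over an affine scheme, again with fibres given by the framed double dual and the cycle.

By (3.3), a sheaf in $F^\flat$ has at most one $\mathcal A$-module structure compatible with its framing. Such a structure solves an inhomogeneous linear system whose linear part is injective, so its existence is a closed condition. Hence $F(\mathcal E_h)$ is closed in $F^\flat$. As $\rho$ is finite, we obtain the required map $f$.

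By Lemma 3.1, $\nu(F(\mathcal E_h))\ge4n-O(d^2)$. Over the locus where $E|_{hC}\cong\mathcal E_h$, the space $F(\mathcal E_h)$ is a torsor under $\operatorname{Aut}(\mathcal E_h)/\mathbb G_m$. This group is connected, of dimension at most $h\cdot h^0(\mathcal End\,\mathcal E)=O(d^2)$. Now apply (2.4) and (2.3). ∎

**Lemma 3.4.** *Suppose that $d=d(\mathcal E)>2g$, and put $n'=n-d/2-C^2/4$. Then*
$$\nu(G_n(\mathcal E))-4n\ \ge\ \min_{\mathcal E'}\big(\nu(G_{n'}(\mathcal E'))-4n'\big)-(4g+4).$$

*Proof.* First let $W$ be any rank-2 bundle on $C$, and let $\Omega\subset H^0(W)$ be the set of nowhere vanishing sections. Put
$$D_i=\{(s,x_1,\dots,x_i)\in H^0(W)\times C^i\mid s(x_1)=\dots=s(x_i)=0\}.$$
By proper descent, $H^*_c(\Omega)$ is the abutment of a spectral sequence with terms $H_c^*(D_i)[-i]$, for $i\ge0$. The fibres of $D_i\to C^i$ are vector spaces of dimension at least $h^0(W)-2i$. So (2.1) and (2.2) give $\nu(\Omega)\ge2h^0(W)$. By (2.4),
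$$\nu(\Omega/\mathbb G_m)\ge2\chi(W)-4.\tag{3.5}$$

Since $d>2g$, we have $\mathcal E=L\oplus L^{-1}$ with $\deg L=d/2$. A sheaf $E\in G_n^C$ lies in $G_n(\mathcal E)$ exactly when it surjects onto $L^{-1}$, and the surjection is unique up to a scalar. Let $E'$ be its kernel. Then $E'(H)\in G^C_{n'}$, and $E$ is equivalent to the pair consisting of $E'$ and a nowhere vanishing map $L^{-1}(-C)\to E'|_C$, taken up to a scalar.

So the part of $G_n(\mathcal E)$ over $G_{n'}(\mathcal E')$ is a bundle with fibre $\Omega/\mathbb G_m$, for a bundle $W$ of degree $d+C^2$. Its structure group $\operatorname{Aut}(\mathcal E')/\mathbb G_m$ is connected of rank at most one. Apply (2.4) to the associated torsor, and to the product of this torsor with the fibre. Together with (3.5), this bounds $\nu$ of our bundle from below by
$$\nu(G_{n'}(\mathcal E'))+2(d+C^2+2-2g)-8.$$
Since $4(n-n')=2d+C^2$, the lemma follows from (2.3). ∎

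**Theorem 3.6.** *There is a constant $c_0$ such that $\nu(G_n^C)\ge4n-\beta(n)$ for all $n$, where $\beta(n)=c_0(1+n^{2/3})$.*

*Proof.* Fix a number $\tau\ge2g+1$. We show by induction on $n$ that, for all $\mathcal E$,
$$\nu(G_n(\mathcal E))\ge4n-c_1\tau^2-(8g+8)\,n/\tau.$$
If $d(\mathcal E)\le\tau$, this follows from Lemma 3.2. Otherwise Lemma 3.4 applies, with $n'\le n-\tau/2$. Finally take $\tau=2g+1+n^{1/3}$ and use (2.3). ∎

## 4. The Uhlenbeck spaces $U_n^C$

Let $U_n^C\subset U_n$ be the open set where $z$ is supported in $X^\circ$. In this section we show that it satisfies the same estimate as $G_n^C$. The method is to resolve $U_n^C$ by Grassmannians over Gieseker spaces.

For $x\in X^\circ$ and $E\in G_m^C$, the spaces $\operatorname{Hom}(E,\mathbb C_x)$ and $\operatorname{Ext}^1(\mathbb C_x,E)$ have dimensions $s+2$ and $s$, for some $s$. Their projectivizations are projective over $G_m^C$. Let $\mathcal Q_x$ and $\mathcal S_x$ be the derived direct images of the constant sheaves on them.

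The next lemma is a form of Jiang's projectivization formula [Jia] which needs no dimension hypothesis. It also holds over all of $G_m$, for any $x\in X$.

**Lemma 4.1.** *We have $\mathcal Q_x\cong\mathbb Q\oplus\mathbb Q(-1)[-2]\oplus\mathcal S_x(-2)[-4]$. The natural map $\mathbb Q\to\mathcal Q_x$ is split injective.*

*Proof.* Represent the derived fibre of $\mathbb E$ at $x$ by a map of vector bundles $F_1\to F_0$, of ranks $a$ and $a+2$. Then $\mathbb P\operatorname{Hom}$ is the zero locus in $\mathbb P(F_0^\vee)$ of a section of $F_1^\vee(1)$. The localized Euler class gives a map $\mathcal Q_x\to\mathbb Q(-1)[-2]$. Multiplying first by the hyperplane class $\zeta$ gives a map $\mathcal Q_x\to\mathbb Q$.

Next, $\mathbb P\operatorname{Ext}^1$ is the space of lines $\lambda\subset\ker(F_1\to F_0)$. Its fibre product with $\mathbb P\operatorname{Hom}$ is the zero locus of a section of $(F_1/\lambda)^\vee(1)$ in the pullback of $\mathbb P(F_0^\vee)$. This gives a map $\mathcal Q_x\to\mathcal S_x(-2)[-4]$.

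On a stalk, the excess Euler classes are $\zeta^s$ and $\sum_i\zeta^{s-1-i}(-\eta)^i$, where $\eta$ is the hyperplane class of $\mathbb P^{s-1}$. So the first two maps extract the coefficients of $\zeta$ and of $1$. The third sends $\zeta^{i+2}$ to $(-\eta)^i$. Together they give an isomorphism. ∎

Let $l=(l_x)$ be a finite collection of positive integers indexed by points of $X^\circ$. Let $A_m(l)$ be the fibre product over $G_m^C$ of the Grassmannians of $l_x$-planes in $\operatorname{Hom}(E,\mathbb C_x)$.

**Lemma 4.2.** *We have $\nu(A_m(l))+\sum_xl_x(l_x-1)\ge4m-\beta(m)$.*

*Proof.* Let $I$ be the space of $r$-tuples of independent lines in a vector space $W$. It is an affine bundle over a flag variety, whose cohomology is generated by the classes of the lines. By Poincaré duality, $H_c^*(I)\to H^*(\mathbb P(W)^r)$ is injective.

The fibre of $I\to\operatorname{Gr}(r,W)$ is the quotient of $GL(r)$ by its maximal torus. The sign representation of the symmetric group occurs once in $H_c^*$ of this fibre, in degree and weight $r(r-1)$. Hence the sign parts of $H_c^*(I)$ and of $H^*(\mathbb P(W)^r)$ both have dimension $\binom{\dim W}r$, and the map between them is an isomorphism.

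Apply this on stalks. It shows that $\Lambda^r\mathcal Q_x$ is the direct image of the constant sheaf on the Grassmannian, shifted by $r(r-1)$ in degree and in weight. The same is true of $\Lambda^r\mathcal S_x$. So we must prove $\nu(K_m(l))\ge4m-\beta(m)$, where
$$K_m(l)=H^*_c\Big(G_m^C,\bigotimes_x\Lambda^{l_x}\mathcal Q_x\Big).$$

By Lemma 4.1, $K_m(l)$ is a direct sum of terms
$$H_c^*\Big(G_m^C,\bigotimes_x\Lambda^{r_x}\mathcal S_x\Big)(-a)[-2a],\qquad a\ge2|r|,\quad |r|=\sum r_x.$$
For $|r|=0$ we use Theorem 3.6. In general, a choice of $r_x$-planes in the spaces $\operatorname{Ext}^1(\mathbb C_x,E)$ is the same as a torsion-free sheaf $E'\supset E$ with $E'/E\cong\bigoplus\mathbb C_x^{r_x}$. This is a point of $A_{m-|r|}(r)$. So the term equals $K_{m-|r|}(r)(-a)[-2a]$, and the lemma follows by induction on $m$. ∎

We now construct the resolution. Let $Y_p$ be the variety of chains $E_0\subsetneq\dots\subsetneq E_p$ of sheaves in $\bigsqcup_m G^C_m$, together with an effective cycle $y$ on $X^\circ$ of degree $n-c_2(E_0)$. A face map omits one sheaf. When it omits $E_0$, it adds the cycle $[E_1/E_0]$ to $y$. The formula $(E_0^{\vee\vee},z(E_0)+y)$ defines a proper map from the realization $|Y|$ to $U_n^C$.

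The fibre over $(V,z)$ is the order complex of the subsheaves $E\subset V$ with $[V/E]\le z$. This is a cone with vertex $V$. Therefore $H^*_c(U^C_n)=H^*_c(|Y|)$, compatibly with weights.

Filter $|Y|$ by $i=n-c_2(E_p)$. The $i$-th graded piece is
$$H^*_c(G^C_{n-i}\times\operatorname{Sym}^iX^\circ,\ \mathcal L).$$
Here the stalk of $\mathcal L$ at $(E,z)$ is the total cochain complex of the spaces of chains $E_0\subsetneq\dots\subsetneq E_p=E$ with $[E/E_0]\le z$. Write $\mathcal L_z$ for the restriction of $\mathcal L$ to $G^C_{n-i}\times\{z\}$.

**Lemma 4.3.** *We have $\nu(H^*_c(G^C_{n-i},\mathcal L_z))\ge4n-\beta(n)$. The stalks of $\mathcal L_z$ vanish in degrees below $3i$.*

*Proof.* For a sheaf $T$ of finite length, let $\mathcal M(T)$ be the total cochain complex of the spaces of chains $0=T_0\subsetneq\dots\subsetneq T_p=T$. We claim that it is acyclic unless $T$ is semisimple.

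The order complex of the nonzero subsheaves of $T$ is a cone, and so is that of the socle of $T$. Their relative cochain complex is thus acyclic. It is filtered by the length of the largest member $T'$ of a chain. The stalks of the graded pieces are shifts of $\mathcal M(T')$, with $T'\subset T$ not semisimple. The claim follows by induction on the length of $T$.

So in computing $\mathcal L_z$ we may keep only the chains for which $E/E_0$ is semisimple. Write $z=\sum i_xx$. Then $\mathcal L_z=\bigotimes_x\mathcal L_x^{\le i_x}$, where $\mathcal L_x^{\le a}$ is built from flags of subspaces of $\operatorname{Hom}(E,\mathbb C_x)$ of dimension at most $a$.

Choose a Hermitian metric on the bundle $F_0^\vee$ of Lemma 4.1. As in Vassiliev's construction [Vas], the spectral theorem identifies the open cone on this complex of flags with the space $\mathcal H_a$ of positive semidefinite operators of rank at most $a$ on $\operatorname{Hom}(E,\mathbb C_x)$. Thus $\mathcal L_x^{\le a}$ is the direct image with proper supports of the constant sheaf on $\mathcal H_a$.

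Pull back to $\mathbb P\operatorname{Hom}(E,\mathbb C_x)$, and let $\Pi$ be the orthogonal projection onto the tautological line. The inclusion $\mathcal H_a\subset\mathcal H_{a+1}$ extends to the proper map
$$\mathcal H_a\times[0,\infty)\to\mathcal H_{a+1},\qquad(A,t)\mapsto A+t\Pi.$$
So after this pullback the inclusion induces zero on $H^*_c$. By Lemma 4.1, the pullback is injective on $H^*_c$. Both statements remain true with any further coefficients on $G^C_{n-i}$.

Consequently the connecting homomorphism embeds $H^k_c(\mathcal H_a)$ in $H_c^{k+1}(\mathcal H_{a+1}-\mathcal H_a)$, with any such coefficients. Put $l=a+1$. The space $\mathcal H_l-\mathcal H_a$ is a bundle of open cones of real dimension $l^2$ over the Grassmannian of $l$-planes. The cohomology of the fibre is $\mathcal M(\mathbb C_x^l)$. It is one-dimensional and lies in degree $l^2$. Its weight is at most $l(l-1)$, since it is built from flag varieties of $\mathbb C^l$.

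Apply this at each $x$ in turn, with $l_x=i_x+1$. We find
$$\nu(H_c^*(G^C_{n-i},\mathcal L_z))\ \ge\ \nu(A_{n-i}(l))+\sum_x\big(4(l_x^2-1)-3l_x(l_x-1)\big).$$
The sum equals $\sum l_x(l_x-1)+4i$, so the first assertion follows from Lemma 4.2. The same argument on a stalk shows that it vanishes in degrees below $\sum(l_x^2-1)$, which is at least $3i$. ∎

Combining Lemma 4.3 with (2.1) and (2.2), we obtain the following.

**Theorem 4.4.** *We have $\nu(U_n^C)\ge4n-\beta(n)$.*

**Lemma 4.5.** *For $\gamma\in H^2(X)\oplus H^4(X)$, the class $\mu(\gamma)$ on $G_n$ is pulled back from $U_n$. Any such class on $U_N$, with $N\ge n$, pulls back to $\mu(\gamma)$ on $G_n$.*

*Proof.* The resolution and the bound on its stalks also apply to $U_n$, with $X$ in place of $X^\circ$. The pieces with $i\ge2$ have no cohomology in degrees below $6$. So it is enough to extend $\mu(\gamma)$ to the part of $|Y|$ with $i\le1$.

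This part is the double mapping cylinder of the maps from $\{E_0\subset E_1\}$ to $G_n$ and to $G_{n-1}\times X$. On $\{E_0\subset E_1\}$ we have $\mu_{E_0}(\gamma)=\mu_{E_1}(\gamma)+\gamma$, so the class extends by the Mayer–Vietoris sequence. The same identity with $E_1/E_0=\mathbb C_{x_0}$, together with Lemma 4.1, gives the second assertion. ∎

## 5. The inclusion $U_n\subset U_{n+1}$

In this section we allow the cycle $z$ to meet $C$, and prove Theorem 1.1. We use a correspondence between Uhlenbeck spaces, similar to the parabolic Uhlenbeck spaces of [BFG].

For a rank-2 twisted bundle $V$, let $R_m(V)$ be the space of sheaves $E$ such that $V\subset E\subset V(C)$, the quotient $E/V$ is a line bundle on $C$, and $c_2(E)-c_1(E)^2/4=m$. The cycle $z(E)$ is the divisor of zeros of $E/V\to V(C)|_C$. The sheaf $E$ is determined by this cycle and by $E^{\vee\vee}\subset V(C)$.

Raising $m$ by one lowers the degree of $E/V$ by one. So Riemann–Roch on $C$ gives the following, uniformly for $V$ in a bounded family.

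**(5.1)** For large $m$, the space $R_m(V)$ is a $\mathbb P^b$-bundle over a component of the twisted Picard variety of $C$, with $b=2m+O(1)$. In each fibre the general sheaf is locally free, and the sheaves with $x_0\in z(E)$ form a linear subspace of codimension $2$.

In particular $G_n$ contains locally free sheaves for all large $n$.

Let $Z_{n,n'}$ be the projective variety of triples $(E,E',f)$, where $E\in G_n$, $E'(-H)\in G_{n'}$, and $f:E\to E'$ is a map, up to a scalar, whose determinant is an equation of $C$. Let $P_{n,n'}$ be the quotient space which remembers only the points $(V,z)$ and $(V',z')$ given by $E$ and $E'$, and the map $f:V\to V'$.

Two triples are identified exactly when they contain a common subtriple of finite colength with equal quotient cycles. One may take their intersection, so the colengths are bounded. This is a closed condition, and $P_{n,n'}$ is compact Hausdorff.

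There are three continuous addition maps on these spaces:

- adding a point of $X$ to $z$;
- adding a point of $X$ to both $z$ and $z'$;
- adding a point of $C$ to $z'$.

Each is induced by choosing subsheaves of colength one compatible with $f$. The choices form a proper surjective family, and continuity follows. These maps also show that $P_{n,n'}$ contains every tuple for which $z-z'$ is effective on $X^\circ$.

Let $P^0_{n,n'}\subset P_{n,n'}$ be the subset where $z=z'$ on $X^\circ$. It is closed, because it is the image of the closed set $Z^0$ on which the flat family $\operatorname{coker}f$ is supported on $C$. The addition maps give continuous bijections, and hence homeomorphisms, as follows.

**(5.2)** The fibre of $P^0_{n,n'}\to U_n$ over $(V,z)$ is $R_m(V)$, with $m=n'-\deg(z|_{X^\circ})$. The fibre of $P^0_{n,n'}\to U_{n'}$ over $(V'(-H),z')$ is $R_m(V'(-C))$, with $m=n-\deg(z'|_{X^\circ})$.

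The line bundle $(V'/V)\otimes\mathcal O_C(z-z')$ varies continuously on $P^0_{n,n'}$. To see this, pull $\operatorname{coker}f$ back to a resolution $S$ of $Z^0$ and filter it by sheaves on $C\times S$. The product of their determinants is a line bundle on $C\times S$ with the stated fibres.

Put $O_n=U_n-U_{n-1}$ and $C^\circ=C-\{x_0\}$. Addition is a proper map $O_n\times C^\circ\to O_{n+1}$. Pullback followed by integration over $C^\circ$ defines
$$e:H_c^{k+2}(O_{n+1})\to H^k_c(O_n)(-1).$$

**Lemma 5.3.** *For fixed $n$ and $k$, the map $e^i:H_c^{k+2i}(O_{n+i})\to H^k_c(O_n)(-i)$ vanishes for large $i$.*

*Proof.* Let $\widetilde O_{n}$ be the preimage of $O_n$ in $P^0_{n,n'}$, and take $n'$ large. By (5.1) and (5.2), each fibre of $\widetilde O_n\to O_n$ is a projective bundle of large rank over the Picard variety. The classes of the Picard variety extend to $\widetilde O_n$. An ample class on $U_{n'}$ is nonzero on the projective spaces, since $z'$ is not constant on them.

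These classes give a basis for the cohomology of every fibre in degrees at most $k+1$. By the Leray–Hirsch argument, $H^k_c(O_n)\to H^k_c(\widetilde O_n)$ is injective.

Now keep $n'$ fixed. Addition lifts to proper maps $\widetilde O_m\times C^\circ\to\widetilde O_{m+1}$. So it is enough to show that $H_c^{k+2i}(\widetilde O_{n+i})=0$ for large $i$. By (5.1) and (5.2), the fibres of $\widetilde O_{n+i}\to U_{n'}$ are fibred by spaces $\mathbb P^b-\mathbb P^{b-2}$, with $b=2i+O(1)$. Their $H_c^*$ vanishes in degrees below $2b-2=4i+O(1)$, and this exceeds $k+2i$ for large $i$. ∎

**Theorem 5.4.** *There is a constant $c$ such that, for $n\ge1$, the restriction $\operatorname{Gr}^W_jH^k(U_{n+1})\to\operatorname{Gr}^W_jH^k(U_n)$ is an isomorphism whenever $4k-3j\le4n-cn^{2/3}$.*

*Proof.* Stratify $O_n$ by the degree $i$ of $z|_C$. The strata are $U^C_{n-i}\times\operatorname{Sym}^iC^\circ$, and the map $e$ respects this stratification. Let $\omega$ generate $H^2_c(C^\circ)$. Then
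$$H_c^*(\operatorname{Sym}^iC^\circ)=\bigoplus_{a+b=i}\Lambda^aH^1(C)\cdot\omega^b,$$
and $e$ acts as $\partial/\partial\omega$. This is surjective with kernel $\Lambda^iH^1(C)$, which is zero for $i>2g$. By Theorem 4.4, the cone of $e$ on $H^*_c(O_n)$, shifted by $[-1]$, satisfies $\nu\ge4n-\beta(n)-8g$.

It follows that $e$ maps onto $\operatorname{Gr}^W_jH^k_c(O_n)$, up to the Tate twist, provided that
$$4k-3j+2<4n-\beta(n+1)-8g.\tag{5.5}$$
Replace $(n,k,j)$ by $(n+1,k+2,j+2)$. The left side grows by $2$. The right side grows by at least $2$ once $n$ exceeds a constant.

For such $n$, therefore, (5.5) implies that every power of $e$ maps onto $\operatorname{Gr}^W_jH^k_c(O_n)$. By Lemma 5.3 this group is zero. Since $H^*_c(O_{n+1})=H^*(U_{n+1},U_n)$, the theorem follows for a sufficiently large $c$. ∎

## 6. The pure cohomology of $U_n$

In this section we identify the stable pure cohomology and prove Theorem 1.2. We close with a remark on what remains open.

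Put $\kappa_l(\gamma)=\int_X\gamma\,\mathrm{ch}_{l+2}(\mathbb E)$. Here $l\ge0$, the class $\gamma$ runs through a homogeneous basis of $H^*(X)$, and the constant $\kappa_0(1)$ is omitted. Thus $\kappa_0=-\mu$. A class on $G_n$ is *tautological* if it is a polynomial in the $\kappa_l(\gamma)$.

The next lemma adapts the diagonal argument of [Bea, Mar].

**Lemma 6.1.** *Suppose that $G_n$ contains a locally free sheaf $V$, and let $n'$ be large. There is an $H^*(G_n)$-linear map $\pi_*:H^*(Z_{n,n'})\to H^*(G_n)$ which sends classes pulled back from $G_{n'}$ to tautological classes. One such class is sent to $1$.*

*Proof.* Let $E\in G_n$ and $E'(-H)\in G_{n'}$. A nonzero map $E'\to E\otimes K_X$ would be injective, so $2K_X-C$ would be effective. Hence $\operatorname{Ext}^2(E,E')=0$, and $R\operatorname{Hom}(E,E')$ is represented by a map of vector bundles $F_0\to F_1$ on $G_n\times G_{n'}$.

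Inside $\mathbb P(F_0)$, the space $\mathbb P\operatorname{Hom}(E,E')$ is the zero locus of a section of $F_1(1)$. Inside this space, the condition on $\det f$ cuts out $Z_{n,n'}$ by $h^0(\mathcal O_X(C))-1$ sections of $\mathcal O(2)$. Let $\epsilon$ be the product of these localized Euler classes.

The fibre of $Z_{n,n'}$ over $V$ is $R_{n'}(V)$, because $E'/V$ has no subsheaf of finite length. This fibre is irreducible, and Riemann–Roch on $C$ gives its dimension as
$$r=2(n'-n)-C\cdot K_X/2.$$
Let $W$ be an irreducible component of $G_{n'}$ containing its image. Define $\pi_*(y)$ by pushing $y\,\epsilon$ forward to $G_n\times G_{n'}$ and integrating over $W$.

The pushforward of $\epsilon$ is a multiple of a Chern class of $F_1-F_0$. By Grothendieck–Riemann–Roch its Künneth components are tautological. This proves the first assertion.

Deformation theory gives $\dim W\ge4n'-3\chi(\mathcal O_X)$. Riemann–Roch on $X$ gives
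$$4n'-3\chi(\mathcal O_X)+\chi(E,E')-h^0(\mathcal O_X(C))=r.$$
So over $\{V\}\times W$ the expected dimension of our zero locus is at least its actual dimension $r$. The two are therefore equal, and $\epsilon$ cuts out a positive multiple of $[R_{n'}(V)]$.

The map $R_{n'}(V)\to G_{n'}$ is finite. Indeed, $\det$ has no zeros on $\mathbb P\operatorname{Hom}(V,E')$, so it defines a finite map to $|C|$. If $\eta$ is ample on $G_{n'}$, it follows that $\pi_*(\eta^r)$ is nonzero at $V$. Being tautological of degree zero, it is a constant. ∎

**Lemma 6.2.** *Fix $k$, and let $n$ be as in Lemma 6.1. For large $N$, every class in $H^k(U_N)$ pulls back to a tautological class on $G_n$.*

*Proof.* Fix $n'$ as in Lemma 6.1. Consider the fibre $\Phi$ of $P_{N,n'}\to U_{n'}$ over $(V'(-H),z')$. A point of $\Phi$ consists of a bundle $V\subset V'$ and an arbitrary effective cycle $y=z-z'|_{X^\circ}$, subject to
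$$c_2(V)+\deg y=N',\qquad N'=N-\deg(z'|_{X^\circ}).$$
Choose one such bundle $V_1$, with $c_2(V_1)$ bounded in terms of $n'$. It gives an embedding $\operatorname{Sym}^{N'-c_2(V_1)}X\to\Phi$.

Stratify both sides by $i=\deg(y|_{X^\circ})$. On the $i$-th stratum, the embedding is the product of the identity of $\operatorname{Sym}^iX^\circ$ with
$$\operatorname{Sym}^{N'-i-c_2(V_1)}C\longrightarrow R_{N'-i}(V'(-C)).$$
Since $X^\circ$ is affine, $H_c^*(\operatorname{Sym}^iX^\circ)$ vanishes in degrees below $2i$. So only bounded values of $i$ contribute in degrees at most $k+2$. For these $i$ and large $N$, the displayed map is a linear embedding of projective bundles of large rank over the Picard variety.

Hence $\Phi$ and the symmetric product have the same cohomology in degrees at most $k+1$, uniformly in $(V',z')$. In this range the cohomology of the symmetric product is freely generated by the restrictions of the $\mu$-classes of $U_N$.

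By the Leray–Hirsch argument, the pullback of any $\alpha\in H^k(U_N)$ to $P_{N,n'}$ has the form $\sum_ip_i(\mu)\,y_i$. Here the $p_i$ are polynomials and the $y_i$ come from $U_{n'}$.

Pull this identity back along $Z_{n,n'}\to P_{n,n'}\to P_{N,n'}$, where the second map adds $(N-n)x_0$ to $z$. Multiply it by a class $y$ from $G_{n'}$ with $\pi_*(y)=1$, and apply $\pi_*$. By Lemmas 4.5 and 6.1,
$$\alpha|_{G_n}=\sum_ip_i(\mu)\,\pi_*(yy_i)$$
is tautological. ∎

**Theorem 6.3.** *For $n\geq 1$, the map $\mu:\operatorname{Sym}(H^2(X)\oplus H^4(X))\to\bigoplus_k\operatorname{Gr}^W_kH^k(U_n)$ is an isomorphism of Hodge structures in every degree $k\le4n-cn^{2/3}$.*

*Proof.* By Theorem 5.4 and Lemma 4.5 we may increase $n$. So assume that $n=n_0+2m$, with $m$ large compared with $k$. Consider the morphism
$$\iota:\operatorname{Hilb}^m(X)\to G_n,\qquad I_\xi\mapsto V_0\otimes I_\xi.$$

By Li, Qin and Wang [LQW], the classes $g_l(\gamma)=\int_X\gamma\,\mathrm{ch}_{l+2}(\mathcal O_\xi)$ generate the cohomology ring of $\operatorname{Hilb}^m(X)$. By Göttsche's formula [Got], its Betti numbers in degrees at most $m$ are those of the polynomial ring on the $g_l(\gamma)$ of positive degree. So these classes have no relations in degree $k$.

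We have $\iota^*\kappa_l(\gamma)=-2g_l(\gamma)$, up to linear terms with smaller $l$. Therefore no nonzero polynomial of degree $k$ in the $\kappa_l(\gamma)$ is killed by $\iota^*$. In particular $\mu$ is injective in degree $k$.

Conversely, let $\alpha\in\operatorname{Gr}^W_kH^k(U_n)$. By Theorem 5.4 it extends to every $U_N$. By Lemma 6.2, its image in $\operatorname{Gr}^W_kH^k(G_n)$ is a polynomial $p$ in the $\kappa_l(\gamma)$.

The composite $\operatorname{Hilb}^m(X)\to U_n$ factors through $\operatorname{Sym}^mX$, whose cohomology is generated by the $g_0(\gamma)$. So $\iota^*p$ is a polynomial in the $\iota^*\mu(\gamma)$. By the independence just proved, $p$ involves only the $\mu(\gamma)$.

Finally, $\operatorname{Gr}^W_kH^k(U_n)\to\operatorname{Gr}^W_kH^k(G_n)$ is injective, because $G_n\to U_n$ is proper and surjective [Del]. Thus $\alpha=p$. The map $\mu$ respects Hodge structures because $c_2(\mathbb E)$ is algebraic. ∎

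*Remark 6.4.* Three questions are left open.

1. The proof uses that elementary modifications never destroy stability, so it does not cover algebraic classes $w$.
2. Theorem 1.1 shows that the pieces of weight $j<k$ stabilize, but we have not identified their limits.
3. The exponent $2/3$ comes from balancing Lemma 3.2 against Lemma 3.4. We do not know the true order of the error term.
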